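\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\let\Im\relax \let\Re\relax
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\se}{\mathsf e}
\newcommand{\sm}{\mathsf m}
\newcommand{\sn}{\mathsf n}
\newcommand{\sq}{\mathsf q}
\newcommand{\fS}{\mathfrak S}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
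\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{The sharp Weyl law for interior transmission eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the exact order of the remainder in the Weyl law for interior transmission eigenvalues. For smooth real coefficients, isotropic or not, satisfying the usual contrast conditions at the boundary, the number of eigenvalues of modulus at most $r^2$ is $c_0r^d+O(r^{d-1})$. This removes the loss $r^\eps$ from the estimate of Petkov and Vodev and answers a question of Vodev. We also compute a second term $c_1r^{d-1}$ and prove that the two-term law always holds in the mean. For a scalar index of refraction $c_1$ is negative, so the remainder is optimal for every domain and every index. An example shows that the two-term law can fail pointwise. The main ingredient is a comparison, in operator norm and arbitrarily close to the real axis, between the Dirichlet-to-Neumann map and the square root of a differential operator on the boundary.
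\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the counting function of the interior transmission eigenvalues. We begin with the problem. Let $\Omega\subset\R^d$, $d\ge2$, be a bounded connected open set with smooth boundary $\Gamma$ and exterior unit normal $\nu$. For $j=1,2$, let $A_j$ be a real symmetric positive definite matrix and $n_j$ a positive function, both smooth on $\overline\Omega$. One looks for $\lambda\in\C$ and $(u_1,u_2)\ne0$ such that
\begin{equation}\label{ite}
\left\{\begin{array}{ll}
\dv(A_j\nabla u_j)+\lambda n_ju_j=0&\text{in }\Omega,\quad j=1,2,\\
u_1=u_2,\quad A_1\nabla u_1\cdot\nu=A_2\nabla u_2\cdot\nu&\text{on }\Gamma.
\end{array}\right.
\end{equation}
The basic case is that of a scalar index of refraction $n$:
\begin{equation}\label{index}
A_1=A_2=I,\qquad n_1=n,\qquad n_2=1,\qquad n\ne1\text{ on }\Gamma.
\end{equation}
The positive eigenvalues then give the frequencies at which the far field patterns fail to be dense, which explains their role in inverse scattering \cite{CK}. The problem is not self-adjoint, and in the case \eqref{index} it is not elliptic. Let $N(r)$ be the number of eigenvalues with $0<|\lambda|\le r^2$, counted with algebraic multiplicity.

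For \eqref{index}, Robbiano \cite{Ro13} proved discreteness, completeness of the generalized eigenfunctions and the bound $N(r)\le Cr^{d+4}$; he allowed complex indices under a sector condition. Bounds of order $r^d$ were then given by Dimassi and Petkov \cite{DP} and by Robbiano \cite{Ro16}. For real $n$, the law $N(r)\sim c_0r^d$ is due to Faierman \cite{Fa} and Robbiano \cite{Ro16}; see Pham and Stefanov \cite{PS} for the ball. Nguyen and Nguyen \cite{NN} and Fornerod and Nguyen \cite{FN} obtained this leading term for matrix coefficients of low regularity.

Petkov and Vodev \cite{PV} showed that parabolic eigenvalue-free regions lead to remainder estimates. For scalar $A_j=a_jI$ with $(a_1-a_2)(a_1n_1-a_2n_2)\neq0$ on $\Gamma$, they obtained the remainder $O_\eps(r^{d-2/5+\eps})$ in general. The best result to date is that of Vodev \cite[Corollary 2.3]{Vo18},
\begin{equation}\label{vodev}
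N(r)=c_0r^d+O_\eps(r^{d-1+\eps})\quad\text{for every }\eps>0.
\end{equation}
It holds when $a_1=a_2=1$ and $n_1\ne n_2$ on $\Gamma$, when the above product is negative, and when it is positive and $n_1/a_1\ne n_2/a_2$ on $\Gamma$. Vodev conjectured there that one can take $\eps=0$; see also \cite{Pe}. The question of remainders for matrix coefficients is raised in \cite{NN}. A remainder was stated by Lakshtanov and Vainberg \cite{LV12} for parameter-elliptic problems, but according to \cite{PV} the proof gives only the leading term. The sharp law of \cite{LV15} concerns another quantity, a signed count of the positive eigenvalues.

Here we prove \eqref{vodev} with $\eps=0$, in all these cases and for matrix coefficients, and we identify the second term.

\subsection{Results}

For $x\in\Gamma$ and $\xi$ tangent to $\Gamma$ at $x$, put
\begin{equation}\label{qm}
q_j(x,\xi)=(A_j\nu\cdot\nu)(A_j\xi\cdot\xi)-(A_j\nu\cdot\xi)^2,\qquad m_j(x)=n_j\,A_j\nu\cdot\nu .
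\end{equation}
We identify tangent and cotangent vectors. We assume that $m_1\ne m_2$ everywhere on $\Gamma$, and that one of the following holds.
\begin{itemize}
\item[(I)] $A_1=A_2$ in $\Omega$.
\item[(A)] $q_1(x,\xi)\ne q_2(x,\xi)$ for all $x\in\Gamma$ and $\xi\ne0$.
\end{itemize}
These are the contrast conditions of \cite{FN} and \cite{NN}. Problem \eqref{index} is of type (I).

Let $\cA$ be the operator $(u_j)\mapsto(-n_j^{-1}\dv A_j\nabla u_j)$ on $L^2(\Omega)^2$, with the maximal domain subject to the boundary conditions in \eqref{ite}. As in \cite{PV}, the multiplicity of $\lambda\neq0$ is the dimension of the corresponding generalized eigenspace of $\cA$. Let $\omega_d$ be the volume of the unit ball of $\R^d$ and
\[
c_0=\frac{\omega_d}{(2\pi)^d}\sum_{j=1}^2\int_\Omega\frac{n_j^{d/2}}{\sqrt{\det A_j}}\,dx .
\]

\begin{theorem}\label{th1}
Under these assumptions, $N(r)=c_0r^d+O(r^{d-1})$ as $r\to\infty$.
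\end{theorem}

\begin{remark}
The proof needs no eigenvalue-free strip or logarithmic region. It shows in passing that there are no eigenvalues with $|\Im\lambda|\ge C|\lambda|^{3/4}$ and $|\lambda|\ge C$.
\end{remark}

For a function $p$ on $T^*\Gamma$, let $\cV(p)=(2\pi)^{1-d}\operatorname{vol}\{|p|\le1\}$. Put
\[
p_\vartheta=\frac{q_1\cos^2\vartheta+q_2\sin^2\vartheta}{m_1\cos^2\vartheta+m_2\sin^2\vartheta},\qquad
c_+=\frac1\pi\int_0^{\pi/2}\cV(p_\vartheta)\,d\vartheta .
\]
Let $c_H=0$ in case (I) and $c_H=\cV\big((q_1-q_2)/(m_1-m_2)\big)$ in case (A). Finally set
\[
c_1=-\tfrac14\cV(q_1/m_1)-\tfrac14\cV(q_2/m_2)-c_++c_H .
\]

\begin{theorem}\label{th2}
Under the same assumptions,
\[
\frac1r\int_0^r\big(N(t)-c_0t^d-c_1t^{d-1}\big)\,dt=o(r^{d-1}).
\]
In case (I) we have $\liminf_{r\to\infty} r^{1-d}(N(r)-c_0r^d)\le c_1<0$, so the remainder in Theorem~\ref{th1} is never $o(r^{d-1})$.
\end{theorem}

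\begin{remark}
For \eqref{index},
\[
c_1=-\frac{\omega_{d-1}}{(2\pi)^{d-1}}\int_\Gamma\Big(\frac{1+n^{\frac{d-1}2}}4+\frac1\pi\int_0^{\pi/2}(n\cos^2\vartheta+\sin^2\vartheta)^{\frac{d-1}2}d\vartheta\Big)dS .
\]
In dimension three this is $c_1=-\frac1{8\pi}\int_\Gamma(1+n)\,dS$.
\end{remark}

The average in Theorem~\ref{th2} cannot be dropped in general. Our example is Maxwell's fish-eye lens, which inherits the eigenvalue clusters of the round sphere.

\begin{theorem}\label{th3}
Consider \eqref{index} with $\Omega=\{|x|<10\}$ and $n=\big(200/(1+|x|^2)\big)^2$. There are $c>0$ and $r_l\to\infty$ such that
\[
N(r_l+2/r_l)-N(r_l-2/r_l)\ge c\,r_l^{d-1}.
\]
In particular $r^{1-d}(N(r)-c_0r^d)$ has no limit.
\end{theorem}

\begin{remark}
Two questions are not addressed. We do not know whether the two-term law holds pointwise under a non-periodicity condition on the rays. Also, unlike the upper bounds of \cite{Ro13,Ro16}, our results are for real coefficients only.
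\end{remark}

\subsection{Outline}

The eigenvalues are governed by the difference $\cN_1-\cN_2$ of two Dirichlet-to-Neumann maps. We multiply it by the sum $\cN_1+\cN_2$, which governs a self-adjoint problem. In Section~\ref{sec:dn} we show that the product is close to an explicit differential operator on $\Gamma$. The tool is a bilinear Rellich identity for complex coefficients, and no parametrix is needed near the glancing set. The use of such an identity to compare a Dirichlet-to-Neumann map with a square root goes back to H\"ormander; see Girouard, Karpukhin, Levitin and Polterovich \cite{GKLP}, where self-adjoint situations are treated. A qualitative approximation at a large constant distance from the real frequency axis was proved by Vodev \cite[Theorems 1.1 and 1.2]{Vo18}.

In Section~\ref{sec:det} we express the counting function through the winding number of a boundary determinant. This reduction follows the scheme of \cite{PV}, with a different determinant.

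In Section~\ref{sec:spec} we bound the winding number and prove the three theorems. The determinant is bounded below only at a large distance from the real axis, and a barrier argument carries this bound down to the axis without loss. The last step, counting zeros of a perturbation determinant on the scale of the remainder, is in the spirit of Markus and Matsaev \cite{MM} and Sj\"ostrand \cite{Sj}.

Appendix~\ref{app:A} fixes the notation and recalls the classical results that we use. Appendix~\ref{app:B} contains two lemmas of function theory.

\section{Estimates on the Dirichlet-to-Neumann maps}\label{sec:dn}

We work semi-classically, with $0<h\le1$ and $z=h^2\lambda$. The norm from $H^s_h(\Gamma)$ to $H^{s'}_h(\Gamma)$ is written $\|\cdot\|_{s,s'}$, and $\|\cdot\|$ means $\|\cdot\|_{0,0}$. On $\Gamma$ we write $(f,g)=\int fg\,dS$ and $\langle f,g\rangle=(f,\bar g)$.

Let $\cN_j(z)f=hA_j\nabla u\cdot\nu$, where $h^2\dv A_j\nabla u+zn_ju=0$ and $u|_\Gamma=f$. Define $L_j$ by $(L_jf,g)=h^2\int_\Gamma q_j(\nabla_\Gamma f,\nabla_\Gamma g)\,dS$, with $q_j$ polarized, and put
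\[
B_j=L_j-zm_j,\qquad D=B_1-B_2,\qquad \cT=\cN_1-\cN_2,\qquad \cS=\cN_1+\cN_2,
\]
\[
\delta(y)=y^{-2}+y^{-3/2}+h^{1/4}y^{-1/2}.
\]
This section is devoted to the following result, which uses no contrast condition.

\begin{theorem}\label{th4}
For $1/2\le|z|\le8$ and $y=|\Im z|/h>0$,
\begin{align}
\|\cN_j(z)-B_j^{1/2}\|&\le C/y,\label{sqrt}\\
\|\cT\cS-D\|_{4,-4}&\le C\delta(y).\label{prod}
\end{align}
\end{theorem}

What matters in \eqref{prod} is that $\int_1^{h^{-1/2}}\delta(y)\,dy$ is bounded. An error of size $1/y$ would not be enough in case (A).

By complex conjugation we may assume that $\theta=\arg z\in(0,\pi)$. Since $\theta\ge\Im z/8$ and the bounds decrease in $y$, it suffices to prove them with $y=\theta/h$. This is the meaning of $y$ in the rest of the section.

\subsection{Estimate on an approximate square root}

\begin{lemma}\label{abs}
Let $\cM$ and $\Lambda$ be classical pseudo-differential operators of order one on $\Gamma$ with the same principal symbol, whose real part is positive. Put $Y[f]=-\Im\langle\cM f,f\rangle$. Assume that for all smooth $f\ne0$ and $g$,
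\[
Y[f]>0,\quad \Re\langle\Lambda f,f\rangle\ge0,\quad\Im\langle\Lambda f,f\rangle\le0,\quad\Im\langle\Lambda^2f,f\rangle\le0,
\]
\[
|\langle(\cM^2-\Lambda^2)f,g\rangle|\le\eps\,Y[f]^{1/2}Y[g]^{1/2}.
\]
Then $\|\cM-\Lambda\|\le C\eps$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
Dividing both operators by $\eps$, we may take $\eps=1$. The operator $Z=\cM-\Lambda$ has order zero, so $\|Z\|<\infty$. Write $\cM=X-iY$ with $X$ and $Y$ symmetric. The operator $X$ is elliptic and bounded below, and it has a basis of smooth eigenfunctions. If $Xf=\xi f$ with $f\neq0$, then
\[
-2\xi\,Y[f]=-\langle(XY+YX)f,f\rangle=\Im\langle\cM^2f,f\rangle\le Y[f].
\]
Hence $X\ge-1/2$.

Let $\omega=e^{i\pi/4}$. With domain $H^1$, the operators $\omega(\cM+1/2)$ and $\omega\Lambda$ are m-sectorial of half-angle $\pi/4$. Thus $U(t)=e^{-t\omega\cM}$ and $U_0(t)=e^{-t\omega\Lambda}$ are analytic semigroups, and $U(t)$, $U_0(t)$ for $0\le t\le1$, as well as $U(1)\cM$ and $\Lambda U_0(1)$, are bounded by an absolute constant. In particular $\|U(1)ZU_0(1)\|\le C$. Since $\cM Z+Z\Lambda=\cM^2-\Lambda^2$, we have on smooth functions
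\begin{equation}\label{syl}
Z=U(1)ZU_0(1)+\omega\int_0^1U(t)(\cM^2-\Lambda^2)U_0(t)\,dt .
\end{equation}
Now $\frac d{dt}\|U^*g\|^2=-\sqrt2\,\langle(X+Y)U^*g,U^*g\rangle$ and $X\ge-1/2$, so
\[
\int_0^1Y[U(t)^*g]\,dt\le C\|g\|^2 .
\]
In the same way $\int_0^1-\Im\langle\Lambda U_0f,U_0f\rangle\,dt\le\|f\|^2$, and therefore
\[
\int_0^1Y[U_0(t)f]\,dt\le(1+\|Z\|)\|f\|^2 .
\]
By \eqref{syl} and the Cauchy--Schwarz inequality, $\|Z\|\le C+C(1+\|Z\|)^{1/2}$.
\end{proof}

\subsection{Estimate on one map}

We drop the index $j$ and rotate the equation by setting
\[
\sA_0=e^{-i\theta/4}A,\qquad \sn_0=e^{-i\theta/4}zn .
\]
A pair $(\sA,\sn)$ of smooth complex coefficients, with $\sA$ symmetric, is called \emph{admissible} if
\[
\|\sA-\sA_0\|_{C^1(\overline\Omega)}+\|\sn-\sn_0\|_{C^1(\overline\Omega)}\le\eps_0\theta .
\]
Define $\sq$ and $\sm$ from $(\sA,\sn)$ by \eqref{qm}. For $(\sA_0,\sn_0)$ they are $e^{-i\theta/2}q$ and $|z|e^{i\theta/2}m$. So if $\eps_0$ is small,
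\begin{equation}\label{signs}
\Im\sA\le-c\theta,\qquad\Im\sn\ge c\theta,\qquad\Im\sq\le-c\theta|\xi|^2,\qquad\Im\sm\ge c\theta .
\end{equation}
The Dirichlet problem for $h^2\dv\sA\nabla u+\sn u=0$ is therefore well posed. Let $\cM f=h\sA\nabla u\cdot\nu$ be its Dirichlet-to-Neumann map. It is a classical pseudo-differential operator with principal symbol $h\sqrt\sq$, and $(\cM f,g)=(f,\cM g)$.

Define $\sB$ by $(\sB f,g)=\int_\Gamma(h^2\sq(\nabla_\Gamma f,\nabla_\Gamma g)-\sm fg)\,dS$. By \eqref{signs}, $i\sB$ is m-accretive and invertible. With $R(t)=(i\sB+t)^{-1}$, put
\begin{equation}\label{bal}
\Lambda=e^{-i\pi/4}(i\sB)^{1/2}=\frac{e^{-i\pi/4}}\pi\int_0^\infty t^{-1/2}\big(1-tR(t)\big)\,dt,\qquad Z=\cM-\Lambda .
\end{equation}
The numerical range of $\Lambda$ lies in the closed fourth quadrant \cite[Theorem V.3.35]{Ka}. Also $\Lambda$ is a classical pseudo-differential operator with principal symbol $h\sqrt\sq$ \cite{Se}. For the pair $(\sA_0,\sn_0)$ we have
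\[
\cM=e^{-i\theta/4}\cN,\qquad\sB=e^{-i\theta/2}B,\qquad\Lambda=e^{-i\theta/4}B^{1/2}.
\]

Let $\se(u,v)=h^2\sA\nabla u\cdot\nabla v-\sn uv$. If $u$ is the solution with trace $f$, and $v$ is any smooth function with trace $g$, Green's formula reads
\begin{equation}\label{green}
h(\cM f,g)=\int_\Omega\se(u,v)\,dx .
\end{equation}
Suppose now that $v$ is a solution too. For a smooth complex vector field $V$ on $\overline\Omega$, with Jacobian matrix $V'$, differentiation gives
\[
\dv\big[h^2(Vu)\sA\nabla v+h^2(Vv)\sA\nabla u-\se(u,v)V\big]=\se_V(u,v).
\]
Here $\se_V$ is defined as $\se$, with the coefficients
\[
\sA_V=V'\sA+\sA V'^T-V(\sA)-(\dv V)\sA,\qquad\sn_V=-\dv(\sn V).
\]
We integrate over $\Omega$, for two kinds of fields. On $\Gamma$ we have
\[
(\sA\nu\cdot\nu)\,\se(u,v)=(\cM f)(\cM g)+h^2\sq(\nabla_\Gamma f,\nabla_\Gamma g)-\sm fg .
\]
Thus, if $V=\sA\tilde\nu$ with $\tilde\nu$ a fixed smooth extension of $\nu$,
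\begin{equation}\label{rel1}
\big((\cM^2-\sB)f,g\big)=\int_\Omega\se_V(u,v)\,dx .
\end{equation}
If instead $V$ is tangent to $\Gamma$,
\begin{equation}\label{rel2}
\big([\cM,hV]f-h(\dv_\Gamma V)\cM f,\,g\big)=\int_\Omega\se_V(u,v)\,dx .
\end{equation}

\begin{lemma}\label{one}
There are $\eps_1,C>0$ such that for every admissible pair and every real $\psi\in C^\infty(\overline\Omega)$ with $|\nabla\psi|\le\eps_1y$,
\[
\|e^\psi Ze^{-\psi}\|\le C/y .
\]
\end{lemma}

\begin{proof}
We apply Lemma~\ref{abs} to $\cM_\psi=e^\psi\cM e^{-\psi}$ and $\Lambda_\psi=e^\psi\Lambda e^{-\psi}$. Since $|h\nabla\psi|\le\eps_1\theta$, it follows from \eqref{signs} that, for $\eps_1$ small and any smooth $w$,
\begin{equation}\label{coer}
-\Im\se(e^{\mp\psi}w,e^{\pm\psi}\bar w)\ge c\theta\,(|h\nabla w|^2+|w|^2).
\end{equation}
The same computation on $\Gamma$ shows that $i\sB_\psi=ie^\psi\sB e^{-\psi}$ is m-accretive. By \eqref{bal}, $\Lambda_\psi=e^{-i\pi/4}(i\sB_\psi)^{1/2}$. So $\Lambda_\psi$ has the sign properties required in Lemma~\ref{abs}.

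Let $u$ and $v$ be the solutions with traces $e^{-\psi}f$ and $e^\psi\bar g$. Put $w_1=e^\psi u$ and $w_2=e^{-\psi}v$. By \eqref{green} and the symmetry of $\cM$,
\[
h\langle\cM_\psi f,f\rangle=\int_\Omega\se(e^{-\psi}w_1,e^\psi\bar w_1),\qquad
h\langle\cM_\psi g,g\rangle=\int_\Omega\se(e^{\psi}w_2,e^{-\psi}\bar w_2).
\]
Hence \eqref{coer} gives $Y[f]\ge cy\|w_1\|^2_{H^1_h(\Omega)}$ and $Y[g]\ge cy\|w_2\|^2_{H^1_h(\Omega)}$. The coefficients of $\se_V$ in \eqref{rel1} are uniformly bounded, so
\[
|\langle(\cM_\psi^2-\sB_\psi)f,g\rangle|=\Big|\int_\Omega\se_V(u,v)\Big|\le C\|w_1\|_{H^1_h}\|w_2\|_{H^1_h}\le\frac Cy\,Y[f]^{1/2}Y[g]^{1/2}.\qedhere
\]
\end{proof}

With $\psi=0$ this proves \eqref{sqrt}.

\subsection{Estimate on the commutators}

From now on $(\sA,\sn)=(\sA_0,\sn_0)$. The complex perturbations and the weights allowed in Lemma~\ref{one} will let us gain a factor $1/y$ from Cauchy's inequality. Put
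\[
\eta=y^{-2}+(h/y)^{1/2}.
\]
We have
\begin{equation}\label{res}
\|R(t)\|_{s,s}\le\frac C{t+\theta},\qquad t\ge0,\quad s=0,\pm2,\pm4 .
\end{equation}
For $s=0$ this follows from \eqref{signs}. For the other values, use that $R(t)$ commutes with the uniformly elliptic operator $\sB$, and duality. Note also that $h\int_0^\infty t^{1/2}(t+\theta)^{-2}dt=C(h/y)^{1/2}$.

\begin{lemma}\label{comm}
For every fixed smooth function $\phi$ and vector field $V$ on $\Gamma$,
\[
\|\cM^2-\sB\|_{2,0}+\|[Z,hV]\|_{2,0}+\|[Z,\phi]\|\le C\eta .
\]
\end{lemma}

\begin{proof}
We may take $\phi$ real, and extend it to $\overline\Omega$. By Lemma~\ref{one}, the entire function $\tau\mapsto e^{\tau\phi}Ze^{-\tau\phi}$ is bounded by $C/y$ for $|\tau|\le cy$, because $e^{i(\Im\tau)\phi}$ is unitary. Cauchy's inequality gives $\|[Z,\phi]\|\le Cy^{-2}$.

Let $V$ be either $\sA_0\tilde\nu$ or a smooth extension of the given tangent field. The pair $(\sA_0+\tau h\sA_V,\sn_0+\tau h\sn_V)$ is admissible for complex $|\tau|\le cy$. On smooth functions, the corresponding $\cM_\tau$, $\Lambda_\tau$ and $Z_\tau$ are holomorphic in $\tau$. We denote by a dot the derivative at $\tau=0$. Lemma~\ref{one} and Cauchy's inequality give $\|\dot Z\|\le Cy^{-2}$. Since $\|\dot\sB\|_{2,0}\le Ch$, formulas \eqref{bal} and \eqref{res} give
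\[
\|\dot\Lambda\|_{2,0}\le C\int_0^\infty t^{1/2}\|R(t)\dot\sB R(t)\|_{2,0}\,dt\le C(h/y)^{1/2}.
\]
Thus $\|\dot\cM\|_{2,0}\le C\eta$.

We now differentiate \eqref{green}, with $u$ and $v$ both solutions. The derivatives of $u$ and $v$ vanish on $\Gamma$ and so do not contribute. We get
\[
(\dot\cM f,g)=\int_\Omega\se_V(u,v)\,dx .
\]
By \eqref{rel1}, this proves the bound on $\cM^2-\sB$. By \eqref{rel2}, it proves $\|[\cM,hV]\|_{2,0}\le C\eta$, because $h\|\cM\|_{2,0}\le Ch(1+1/y)\le C\eta$. Finally $\|[\sB,hV]\|_{2,0}\le Ch$, so $\|[\Lambda,hV]\|_{2,0}\le C(h/y)^{1/2}$ by the computation made for $\dot\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th4}]
It remains to prove \eqref{prod}. We restore the index $j$ and write $\|\cdot\|_*=\|\cdot\|_{4,-4}$. We have
\[
e^{-i\theta/2}(\cT\cS-D)=(\cM_1^2-\sB_1)-(\cM_2^2-\sB_2)+[\cM_1,\cM_2],
\]
\[
[\cM_1,\cM_2]=[Z_1,Z_2]+[Z_1,\Lambda_2]+[\Lambda_1,Z_2]+[\Lambda_1,\Lambda_2].
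\]
The terms $\cM_j^2-\sB_j$ and $[Z_1,Z_2]$ are $O(\eta)$, and $\eta\le\delta(y)$.

The operator $\sB_2$ is a finite sum, with bounded scalar coefficients, of products of at most two factors of the form $hV$ or $\phi$. So $\|[Z_1,\sB_2]\|_*\le C\eta$ by Lemma~\ref{comm}. Using $\|Z_1\|\le C/y$ and $[Z_1,R_2]=-R_2[Z_1,i\sB_2]R_2$, we obtain
\[
\|[Z_1,\Lambda_2]\|_*\le C\int_0^\infty t^{1/2}\min\Big(\frac1{yt},\frac\eta{t^2}\Big)dt\le C(\eta/y)^{1/2}\le C\delta(y).
\]
The term $[\Lambda_1,Z_2]$ is treated in the same way.

Finally $\|[\sB_1,\sB_2]\|_*\le Ch$ and $[R_1,R_2]=R_1R_2[i\sB_1,i\sB_2]R_2R_1$. With $\beta=(t+\theta)^{-1}(s+\theta)^{-1}$, this gives
\[
\|[R_1(t),R_2(s)]\|_*\le C\min(\beta,h\beta^2)\le Ch^{3/4}\beta^{7/4}.
\]
Therefore
\[
\|[\Lambda_1,\Lambda_2]\|_*\le Ch^{3/4}\Big(\int_0^\infty\frac{t^{1/2}\,dt}{(t+\theta)^{7/4}}\Big)^2=Ch^{3/4}\theta^{-1/2}=Ch^{1/4}y^{-1/2}.\qedhere
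\]
\end{proof}

\section{Reduction to a determinant}\label{sec:det}

From now on $h$ is small, and we put $M=h^{1-d}$ and $\mu=m_1-m_2$. We give $L^2(\Gamma)$ the equivalent norm defined by $|\mu|\,dS$. The sign of $\mu$ is locally constant, so
\[
H=\mu^{-1}(L_1-L_2)=h^2H_0
\]
is self-adjoint, and $D=\mu(H-z)$. In case (I), $H=0$. In case (A), $H_0$ is elliptic, and it is bounded above or below on each component of $\Gamma$.

\subsection{Construction of the determinant}

We denote the Schatten classes by $\fS_p$.

\begin{proposition}\label{det}
In the disc $|z|<8$ there are a holomorphic family $\cJ(z)$ with $\|\cJ\|\le1/2$ and a finitely meromorphic family $\cK(z)$ of trace class operators, with real poles, such that
\begin{equation}\label{fact}
\cT\cS=\mu\,(1+\cK)(1+\cJ)(H-z).
\end{equation}
For $|z|\ge1/2$, $y=|\Im z|/h>0$ and $0<p<1$,
\begin{equation}\label{K1}
\|\cK\|_{\fS_p}^p\le C_pM\big(\delta(y)(1+1/y)\big)^p .
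\end{equation}
If moreover $y\ge1$, then
\begin{equation}\label{K2}
\|\cK\|\le\frac{C\delta(y)}{hy},\qquad
\|\cK\|_{\fS_1}\le CM\delta(y)\log\frac1h,\qquad
\|\cK\|_{\fS_{7/6}}^{7/6}\le \frac{CM\delta(y)^{7/6}}{(hy)^{1/6}} .
\end{equation}
\end{proposition}

\begin{proof}
Let $Q=H$ in case (A) and $Q=-h^2|\mu|^{-1}\Delta_\Gamma$ in case (I). Fix $\chi\in C_0^\infty(\R)$, equal to $1$ on so large an interval that Lemma~\ref{high} applies to $\Theta=1-\chi(Q)$. Let $\Pi$ be the spectral projector of $Q$ on a fixed compact interval containing $\operatorname{supp}\chi$ and $[-16,16]$. It has rank $O(M)$, it commutes with $H$, and $1-\Pi=\Theta(1-\Pi)=(1-\Pi)\Theta$.

Put $W=\mu^{-1}(\cT\cS-D)$. By Lemma~\ref{high}, $W\Theta=hE+\cR$. Here $E$ is holomorphic, in $\Psi^1_h$ in case (A) and in $z\Psi_h^{-1}$ in case (I). The remainder $\cR$ is meromorphic and smoothing, and it is $O(h^\infty(1+y^{-2}))$ in every $\fS_p$. We set
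\[
\cJ=hE(1-\Pi)(H-z)^{-1},\qquad
\cK=\big(W\Pi+\cR(1-\Pi)\big)(H-z)^{-1}(1+\cJ)^{-1}.
\]
In both cases $\cJ$ is holomorphic and $O(h)$. Since $\cT\cS=\mu(H-z+W)$, identity \eqref{fact} holds, and it shows that $\cK$ is finitely meromorphic.

We claim that $\|W\Pi\|\le C\delta(y)$. For $\Pi W\Pi$ this is \eqref{prod}. For $(1-\Pi)W\Pi$ we transpose: $(\Theta W)^t=(\cS\cT-D)\mu^{-1}\Theta^t$. Lemma~\ref{high} then gives the bound $Ch+O(h^\infty y^{-2})$, which is at most $C\delta(y)$.

Let $s_k$ be the nonzero singular values of $\Pi(H-z)^{-1}$, in decreasing order. There are $O(M)$ of them, and $s_k\le1/(hy)$. For $|z|\ge1/2$, the number of eigenvalues of $H$ on the range of $\Pi$ within distance $\ell$ of $z$ is at most $C(\ell+h)M$. This is clear for $\ell\ge1/4$. For $\ell<1/4$ it follows from \eqref{weylH} in case (A), and there are no such eigenvalues in case (I). Taking $\ell=1/s_k$, we get
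\[
s_k\le\min\Big(C\big(1+\tfrac1y\big)\frac Mk,\ \frac1{hy}\Big).
\]
Summing over $k\le CM$ gives \eqref{K1} and \eqref{K2}. The contribution of $\cR$ is smaller than each of these bounds.
\end{proof}

We define
\[
g(z)=\det(1+\cK(z)).
\]
This function is meromorphic in $|z|<8$. It is not identically zero, since $\|\cK(i)\|<1$ by \eqref{K2}.

\subsection{Zeros and poles}

We use the theory of Gohberg and Sigal \cite{GS}. A finitely meromorphic Fredholm family $F$ on a connected set, invertible at one point, has a finitely meromorphic inverse. Its order at a point,
\[
\ord F=\frac1{2\pi i}\tr\oint F^{-1}F'\,d\lambda,
\]
is an integer and is additive under products. It is the order of $\det F$ when $F-1$ takes its values in the trace class.

Let $T(\lambda)=h^{-1}\cT(h^2\lambda)$ and $S(\lambda)=h^{-1}\cS(h^2\lambda)$. These families do not depend on $h$. The operator $S$ is elliptic of order $1$, and it is invertible off $[0,\infty)$ by Green's formula. By Lemma~\ref{param}, $T$ is elliptic of order $1$ in case (A), and of order $-1$ for $\lambda\ne0$ in case (I). By \eqref{fact} at $z=i$, it is invertible at one point.

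Let $\cA_D$ and $\cA_N$ be the decoupled Dirichlet and Neumann realizations of the pair of differential expressions defining $\cA$. Let $\cA_+$ be the realization with the conditions
\[
u_1=u_2,\qquad A_1\nabla u_1\cdot\nu+A_2\nabla u_2\cdot\nu=0 .
\]
These three operators are self-adjoint on $L^2(n_1dx)\oplus L^2(n_2dx)$. The form domain of $\cA_+$ lies between those of $\cA_D$ and $\cA_N$. The next lemma is \cite[Corollary 3.2]{PV}; we repeat the argument for matrix coefficients.

\begin{lemma}\label{mult}
At every $\lambda\ne0$,
\[
\mult\cA=\mult\cA_D+\ord T,\qquad\mult\cA_+=\mult\cA_D+\ord S .
\]
\end{lemma}

\begin{proof}
Let $K_j(\lambda):H^{-1/2}(\Gamma)\to L^2(\Omega)$ be the Poisson operator of the $j$-th equation, and let $K_j^t$ be its transpose for the measures $n_jdx$ and $dS$. By Green's formula, the solution of the Dirichlet problem with source $F$ has conormal derivative $-K_j^tF$. Consequently the $\lambda$-derivative of the unscaled Dirichlet-to-Neumann map is $-K_j^tK_j$. Put $Kf=(K_1f,K_2f)$ and $K^\pm(F_1,F_2)=K_1^tF_1\pm K_2^tF_2$. Solving for the common trace of $u_1$ and $u_2$ gives
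\begin{align}
(\cA-\lambda)^{-1}&=(\cA_D-\lambda)^{-1}+KT^{-1}K^-,& K^-K&=-T',\notag\\
(\cA_+-\lambda)^{-1}&=(\cA_D-\lambda)^{-1}+KS^{-1}K^+,& K^+K&=-S'.\label{krein}
\end{align}
We integrate on a small circle and take traces. The singular parts have finite rank, so the factors may be permuted cyclically under the trace of the integral. This gives the lemma.
\end{proof}

Let $N_D$, $N_N$, $N_+$ and $N_H$ count the eigenvalues with $0<|\lambda|\le r^2$ of $\cA_D$, $\cA_N$, $\cA_+$ and $H_0$. Thus $N_H=0$ in case (I). By \eqref{fact} and Lemma~\ref{mult}, at $z=h^2\lambda\ne0$,
\begin{equation}\label{div}
\ord g=\mult\cA+\mult\cA_+-2\mult\cA_D-\mult H_0 .
\end{equation}
In particular $N(r)$ is finite. The order $\kappa$ of $g$ at $0$ is that of $TS(H_0-\lambda)^{-1}$, so it does not depend on $h$. Put
\begin{equation}\label{ng}
n_g(r)=N(r)+N_+(r)-2N_D(r)-N_H(r)+\kappa .
\end{equation}
If $g$ has no zero or pole on the circle $|z|=\sigma$, its winding number on this circle is $n_g(\sqrt\sigma/h)$.

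\section{Spectral results}\label{sec:spec}

\subsection{Estimate on the winding number}

\begin{proposition}\label{wind}
Uniformly for those $\sigma\in[1,4]$ such that $g$ has no zero or pole on $|z|=\sigma$,
\[
|n_g(\sqrt\sigma/h)|\le CM,\qquad\int_0^{2\pi}\big|\log|g(\sigma e^{i\vartheta})|\big|\,d\vartheta\le CMh^{1/2}\log\frac1h .
\]
\end{proposition}

\begin{proof}
Put $a=h^{-1/4}$ and $b=C_0h^{-1/2}$. By \eqref{K2}, we can fix $C_0$ so large that $\|\cK\|\le1/2$ for $|\Im z|\ge hb/2$ and $|z|\ge1/2$. In that region $\log g=\tr\log(1+\cK)$ satisfies
\[
|\log g|\le2\|\cK\|_{\fS_1}\le CMh^{1/2}\log\frac1h .
\]
So this part of the circle contributes acceptably to both quantities.

The rest of the circle is covered by four arcs
\[
z=\pm\sigma e^{\pm h\zeta},\qquad\zeta\in[0,ib],
\]
with independent signs. We fix one of them and regard $g$ and $\cK$ as functions of $\zeta$ for $|\zeta|\le10C_1b$, where $C_1$ is the constant of Lemma~\ref{barrier}. In this proof $y=\Im\zeta$. Then $|y|$ is comparable to $|\Im z|/h$, so \eqref{K1} and \eqref{K2} hold with $|y|$ in place of $y$.

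\emph{Step 1: upper bound.} A direct bound on $g$ would lose a logarithm near $y=b$. We avoid this by setting
\[
\varphi(\zeta)=\tr\cK(\zeta+ia),\qquad F=ge^{-\varphi}.
\]
For $y\ge-a/2$, the function $\varphi$ is holomorphic and, by \eqref{K2},
\begin{equation}\label{phi}
|\varphi|\le CMa^{-3/2}\log\frac1h\le CMa^{-5/4}.
\end{equation}
We claim that, for $y\ge1$ and $|\zeta|\le C_1b$,
\begin{equation}\label{upper}
\log|F|\le CM\big(y^{-5/4}+b^{-1/4}y^{-3/4}\big).
\end{equation}
If $y\le a$, then $\delta(y)\le Cy^{-3/2}$. The claim follows from \eqref{phi}, from \eqref{K1} with $p=5/6$, and from the inequality $\log|g|\le C_p\|\cK\|_{\fS_p}^p$, valid for $p\le1$.

If $y\ge a$, then $\delta(y)\le Ch^{1/4}y^{-1/2}$. We write
\[
F={\det}_2(1+\cK)\,\exp\big(\tr\cK(\zeta)-\tr\cK(\zeta+ia)\big).
\]
By \eqref{K2} and Cauchy's inequality, the exponent has modulus at most
\[
C\frac ay\,Mh^{1/4}y^{-1/2}\log\frac1h=CMy^{-3/2}\log\frac1h\le CMy^{-5/4}.
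\]
Since $\log|(1+w)e^{-w}|\le C|w|^{7/6}$, Weyl's inequality between eigenvalues and singular values gives
\[
\log|{\det}_2(1+\cK)|\le C\|\cK\|_{\fS_{7/6}}^{7/6}\le CMh^{1/8}y^{-3/4}\le CMb^{-1/4}y^{-3/4}.
\]
This proves \eqref{upper}. At $\zeta=ib$ we have $\|\cK\|\le1/2$, so the last estimate holds there for the absolute value of the logarithm. Hence
\begin{equation}\label{lower}
\log|F(ib)|\ge-CM/b .
\end{equation}

\emph{Step 2: the segment $[it_0,ib]$.} By \eqref{upper} and \eqref{lower}, Lemma~\ref{barrier} applies to $(CM)^{-1}\log|F|$. For every $t\in[t_0,b]$ it gives a point $\zeta_t$ with
\[
|\zeta_t|=t,\qquad\Im\zeta_t\ge2t/t_0,\qquad\log|F(\zeta_t)|\ge-CM/t .
\]
On the set $\{|\zeta|<3t,\ y>t/t_0\}$ we have $\log|F|\le CM/t$ by \eqref{upper}. We apply Lemma~\ref{arg} after dilation by $t$. On the segment $[it,i\min(2t,b)]$, the increment of $\arg F$ is $O(M/t)$ and the integral of $|\log|F||$ is $O(M)$. Summing over dyadic $t$, we obtain $O(M)$ and $O(M\log\frac1h)$ respectively on $[it_0,ib]$.

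\emph{Step 3: the segment $[0,it_0]$.} Let $\xi_k$ be the poles of $F$ in $|\zeta|\le4t_0$, repeated according to their order. They are real. By \eqref{div}, \eqref{weyl} and \eqref{weylH}, there are $O(M)$ of them. The function $F_1=F\prod_k(\zeta-\xi_k)$ is holomorphic in this disc. By \eqref{phi} and \eqref{K1} with $p=1/6$, it satisfies $\log|F_1|\le CM|y|^{-1/2}$ there.

Since $|y|^{-1/2}$ is locally integrable, the mean value inequality gives $\log|F_1|\le CM$ for $|\zeta|\le3t_0$. Moreover $\log|F_1(\zeta_{t_0})|\ge-CM$, because $\Im\zeta_{t_0}\ge2$. By Lemma~\ref{arg}, the increment of $\arg F_1$ and the integral of $|\log|F_1||$ on $[0,it_0]$ are $O(M)$. Each factor $\zeta-\xi_k$ contributes $O(1)$ to these quantities, so the same holds for $F$.

We return to $g=Fe^\varphi$ by \eqref{phi}. The increment of $\arg g$ along the arc is $O(M)$. Since $|d\vartheta|=h\,dy$, the contribution of the arc to the integral is at most $ChM(\log\frac1h+ba^{-5/4})\le CMh^{1/2}$.
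\end{proof}

\subsection{Proof of Theorem~\ref{th1}}

Take $h=1/r$ and let $\sigma$ decrease to $1$ in Proposition~\ref{wind}. As $n_g$ is right-continuous, $n_g(r)=O(r^{d-1})$. By the min-max principle, $N_D-O(1)\le N_+\le N_N+O(1)$. So \eqref{weyl} gives $N_+-N_D=O(r^{d-1})$. Also $N_H=O(r^{d-1})$. By \eqref{ng},
\begin{equation}\label{dec}
N=N_D-(N_+-N_D)+N_H+n_g-\kappa .
\end{equation}
Hence $N(r)=c_0r^d+O(r^{d-1})$. \qed

\subsection{Proof of Theorem~\ref{th2}}

Let $f$ be a function with $|f(r)|\le C(1+r)^{d-1}$. We write $f\approx c\,r^{d-1}$ if $h^{d-1}f(s/h)$ tends to $cs^{d-1}$, in the sense of distributions in $s>0$, as $h\to0$. This implies
\[
\int_0^r(f(t)-ct^{d-1})\,dt=o(r^d).
\]
By weak compactness and the uniqueness of the Laplace and Stieltjes transforms, it is enough to check convergence against the functions $se^{-\tau s^2}$, $\tau>0$. It is also enough to check it against the functions $s(s^2-z)^{-p-1}$, $z<0$, for one large integer $p$. We examine the terms of \eqref{dec} in turn.

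By Jensen's formula and Proposition~\ref{wind}, for $1\le\sigma_1<\sigma_2\le4$,
\[
\int_{\sigma_1}^{\sigma_2}n_g(\sqrt\sigma/h)\,\frac{d\sigma}\sigma
=\frac1{2\pi}\int_0^{2\pi}\log\Big|\frac{g(\sigma_2e^{i\vartheta})}{g(\sigma_1e^{i\vartheta})}\Big|\,d\vartheta=o(M).
\]
Rescaling $h$ extends the conclusion to every compact interval of $(0,\infty)$. Thus $n_g\approx0$.

By \eqref{weylH}, $N_H\approx c_Hr^{d-1}$. By \eqref{weyl} and the heat expansion \eqref{heat},
\[
N_D-c_0r^d\approx-\tfrac14\big(\cV(q_1/m_1)+\cV(q_2/m_2)\big)r^{d-1}.
\]

It remains to treat $N_+-N_D$. We differentiate \eqref{krein} $p-1$ times, for $\lambda<0$ and $p$ large. Each resulting term contains a factor of trace class, so we may permute the factors under the trace, as in \cite{BLL}. In semi-classical variables this gives, for $z<0$,
\[
(p-1)!\,\tr\big[(h^2\cA_+-z)^{-p}-(h^2\cA_D-z)^{-p}\big]=-\tr\,\partial_z^{p-1}(\cS^{-1}\partial_z\cS).
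\]
We apply Lemma~\ref{param} with $\Theta=1$. It shows that $\partial_z^{p-1}(\cS^{-1}\partial_z\cS)$ belongs to $\Psi_h^{-2p}$ and has principal symbol $\partial_z^p\log(\rho_1+\rho_2)$, where $\rho_j=(q_j-zm_j)^{1/2}$. The classical integral
\[
\log\frac{\rho_1+\rho_2}2=\frac1\pi\int_0^{\pi/2}\log(\rho_1^2\cos^2\vartheta+\rho_2^2\sin^2\vartheta)\,d\vartheta
\]
yields
\[
-\partial_z^p\log(\rho_1+\rho_2)=\frac{(p-1)!}\pi\int_0^{\pi/2}(p_\vartheta-z)^{-p}\,d\vartheta .
\]
The trace of the operator is $(2\pi h)^{1-d}$ times the integral of its principal symbol, up to $O(h^{2-d})$. Since $p_\vartheta$ is homogeneous of degree two in $\xi$, we obtain
\[
\lim_{h\to0}h^{d-1}\tr\big[(h^2\cA_+-z)^{-p}-(h^2\cA_D-z)^{-p}\big]=\int_0^\infty(s^2-z)^{-p}\,d(c_+s^{d-1}).
\]
An integration by parts now gives $N_+-N_D\approx c_+r^{d-1}$.

Altogether $N-c_0r^d\approx c_1r^{d-1}$, which proves the first assertion. In case (I) we have $c_H=0$, so $c_1<0$, and the second assertion follows from the first. \qed

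\subsection{Proof of Theorem~\ref{th3}}

Let $\varpi=2/(1+|x|^2)$, so that $n=10^4\varpi^2$ and $\varpi^2dx^2$ is the round metric of $S^d$. If $Y$ is a spherical harmonic of degree $l$ on $S^d$, the conformal covariance of the Laplacian shows that $w=\varpi^{(d-2)/2}Y$ satisfies
\[
\Delta w+\lambda_lnw=0,\qquad\lambda_l=10^{-4}\big(l(l+d-1)+d(d-2)/4\big).
\]
For each $k\le l$ we can take $Y$ to be a function of $|x|$ times any spherical harmonic of degree $k$ on $S^{d-1}$.

Let $l/2\le k\le l$, with $l$ large. In the radial equation on $S^d$, the centrifugal potential is $k(k+d-2)/(|x|\varpi)^2$. For $|x|\ge5$ it is at least $1.69\,l^2$, while the energy is $l(l+d-1)$. By Agmon's estimate, the normalized $Y$ is $O(e^{-cl})$ in $H^1(\{6\le|x|\le10\})$. Cutting $w$ off in this region gives a quasimode. So $\cA_D$ has an eigenvalue of angular degree $k$ within $o(1)$ of $\lambda_l$, uniformly in $k$.

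Put $r_l=\lambda_l^{1/2}$ and $h=1/r_l$. By \eqref{weyl}, there is a circle centered at $\lambda_l$, of radius between $1$ and $2$, at distance at least $cl^{-d}$ from the spectrum of $\cA_D$. On the harmonics of degree $k$, the operator $-h^2\Delta_\Gamma$ is a scalar $\beta_k\in[24,101]$, and $\cT$ is a scalar $t_k(z)$. On $\Gamma$ we have $m_2=1<m_1=(200/101)^2<4$, so these frequencies are elliptic for $z$ near $1$. By Lemma~\ref{param}, on the circle,
\[
t_k(z)=\sqrt{\beta_k-m_1}-\sqrt{\beta_k-1}+O(h).
\]
This has negative real part, so the winding number of $t_k$ is zero.

All the operators in the proof of Lemma~\ref{mult} commute with rotations, so that lemma holds separately in each angular degree. In degree $k$, the operators $\cA$ and $\cA_D$ therefore have the same number of eigenvalues inside the circle. This number is at least the dimension of the space of harmonics of degree $k$ on $S^{d-1}$, which is at least $ck^{d-2}$. Summing over $k$, we find at least $cl^{d-1}$ transmission eigenvalues with $|\lambda-\lambda_l|\le2$. \qed

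\appendix

\section{Notation and classical tools}\label{app:A}

\subsection{Sobolev spaces and self-adjoint asymptotics}

The norm of $H^s_h(\Gamma)$ is $\|(1-h^2\Delta_\Gamma)^{s/2}f\|_{L^2}$, and $\|w\|^2_{H^1_h(\Omega)}=\|w\|_{L^2}^2+\|h\nabla w\|_{L^2}^2$. We denote by $\Psi^k_h$ the semi-classical pseudo-differential operators of order $k$ on $\Gamma$, with principal symbols taken modulo $h\Psi_h^{k-1}$; see \cite[Chapter 14]{Zw}. We write $\cR=O(h^\infty\beta)$ if $\|\cR\|_{-s,s}\le C_{s,k}h^k\beta$ for all $s$ and $k$.

We use three results on self-adjoint operators. The first is the sharp Weyl law for smooth boundary value problems, \cite{Iv} and \cite[Section 1.2]{SV}:
\begin{equation}\label{weyl}
N_D(r)=c_0r^d+O(r^{d-1}),\qquad N_N(r)=c_0r^d+O(r^{d-1}).
\end{equation}
The second is H\"ormander's theorem \cite{Ho}. In case (A), applied on each component of $\Gamma$, it gives
\begin{equation}\label{weylH}
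N_H(r)=c_Hr^{d-1}+O(r^{d-2}).
\end{equation}
The third is the two-term heat expansion for Dirichlet operators of Laplace type \cite{BG}. As $\tau\to0$,
\begin{equation}\label{heat}
\tr e^{-\tau\cA_D}=c_0\,\Gamma(\tfrac d2+1)\,\tau^{-\frac d2}-\frac14\sum_{j=1}^2\cV(q_j/m_j)\,\Gamma(\tfrac{d+1}2)\,\tau^{-\frac{d-1}2}+O(\tau^{1-\frac d2}).
\end{equation}
Here $\Gamma(\cdot)$ is Euler's function. We have used that $q_j/m_j$ is dual to the metric induced on the boundary by $n_jA_j^{-1}$.

\subsection{Parametrices in the elliptic region}

Let $d_h(z)$ be the minimum of $1$ and the distance from $z$ to the spectrum of $h^2\cA_D$. Let $\rho_j=(q_j-zm_j)^{1/2}$, with positive real part. The following lemma is classical; see for instance \cite[Section 2]{PV}. We recall the construction because we need its dependence on the parameters.

\begin{lemma}\label{param}
Let $z$ range over a closed disc, and let $\Theta\in\Psi^0_h$ have principal symbol $\Theta_0$. Assume that $q_j-zm_j\notin(-\infty,0]$ on the wave front set of $\Theta$, for $j=1,2$. Then
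\[
\cN_j(z)\Theta=\widetilde\cN_j(z)+O(h^\infty d_h^{-1}).
\]
Here $\widetilde\cN_j\in\Psi^1_h$ is holomorphic in $z$, is microlocalized in the wave front set of $\Theta$, and has principal symbol $\rho_j\Theta_0$. Moreover $\partial_z^k\widetilde\cN_j\in\Psi_h^{1-2k}$. In case (I), $z^{-1}(\widetilde\cN_1-\widetilde\cN_2)$ is holomorphic with values in $\Psi_h^{-1}$, and its principal symbol is $-(m_1-m_2)\Theta_0/(\rho_1+\rho_2)$.
\end{lemma}

\begin{proof}
We drop $j$ and use boundary normal coordinates $(x',x_d)$ for the metric $A^{-1}$. Put $x_d=ht$ and expand the coefficients in Taylor series in $x_d$. We look for a Poisson operator with symbol $\sum_lh^la_l(t,x',\xi)$, equal at $t=0$ to the symbol of $\Theta$. With $\varrho=\rho/(A\nu\cdot\nu)^{1/2}$, this leads to equations $(-\partial_t^2+\varrho^2)a_l=f_l$, where $f_l$ is determined by the previous terms. Their decaying solutions are finite sums
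\[
a_l=e^{-t\varrho}\sum_it^ia_{l,i}(x',\xi),
\]
with $a_{l,i}$ a symbol of order $i-l$.

Asymptotic summation and a cutoff in $x_d$ give an operator $\widetilde K$, holomorphic in $z$, with trace $\Theta$. It solves the equation up to a smoothing error $O(h^\infty)$. We take for $\widetilde\cN$ its semi-classical conormal derivative. The error is corrected by the Dirichlet resolvent, which gives the remainder.

The parameters $z$ and $n$ enter only through the product $zn$, which has weight two in this construction. Hence a derivative in $z$ lowers every order by two. In case (I), we carry out the construction for $n=n_2+\tau(n_1-n_2)$, $0\le\tau\le1$; the ellipticity assumption holds for all these $\tau$. A derivative in $\tau$ lowers every order by two and produces a factor $z$. Integrating in $\tau$ gives the last assertion.
\end{proof}

\begin{lemma}\label{high}
Let $|z|\le8$, and let $\Theta\in\Psi^0_h$ have its wave front set in $\{q_j>9m_j,\ j=1,2\}$. Then
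\[
(\cT\cS-D)\Theta=hE(z)+O(h^\infty d_h^{-2}),
\]
where $E$ is holomorphic with values in $\Psi^1_h$ in case (A), and $E/z$ is holomorphic with values in $\Psi_h^{-1}$ in case (I). The same holds with $\cS\cT$ in place of $\cT\cS$.
\end{lemma}

\begin{proof}
Choose $\Theta'\in\Psi_h^0$, microlocally equal to $1$ near the wave front set of $\Theta$ and satisfying the hypothesis of Lemma~\ref{param}. We apply that lemma to $\cS\Theta$ and to $\cT\Theta'$. By elliptic regularity, $\|\cN_j\|_{s+1,s}\le C_sh^{-C_s}d_h^{-1}$ for $s\ge1$. Hence $\cT\cS\Theta$ is the product of the two parametrices, up to $O(h^\infty d_h^{-2})$. We conclude by the symbolic calculus, since $(\rho_1-\rho_2)(\rho_1+\rho_2)$ is the principal symbol of $D$. The proof for $\cS\cT$ is the same.
\end{proof}

\section{Two lemmas of function theory}\label{app:B}

The first lemma is standard.

\begin{lemma}\label{arg}
Let $\mathcal C$ be a compact subset of a bounded connected open set $\mathcal U\subset\C$. Let $F$ be holomorphic in $\mathcal U$, with $\log|F|\le\gamma$ in $\mathcal U$ and $\max_{\mathcal C}\log|F|\ge-\gamma$. On every segment in $\mathcal C$ free of zeros of $F$, the increment of $\arg F$ and the integral of $|\log|F||$ are at most $C\gamma$ in modulus. The constant depends only on $\mathcal U$ and $\mathcal C$.
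\end{lemma}

\begin{proof}
We apply the Riesz decomposition and Harnack's inequality to the nonnegative superharmonic function $\gamma-\log|F|$. On a fixed neighborhood of $\mathcal C$ this gives
\[
\log|F|=\sum_k\log|\zeta-\zeta_k|+v,
\]
where the sum has at most $C\gamma$ terms and $v$ is harmonic with $|v|\le C\gamma$. Each term of the sum contributes $O(1)$ to the two quantities. The function $v$ contributes $O(\gamma)$, by the interior gradient estimate.
\end{proof}

\begin{lemma}\label{barrier}
There are absolute constants $t_0\ge2$, $C_1\ge3$ and $C$ with the following property. Let $b\ge t_0$, and let $u$ be subharmonic near $\{|\zeta|\le C_1b,\ y=\Im\zeta\ge1\}$. Assume that on this set
\[
u\le y^{-5/4}+b^{-1/4}y^{-3/4},\qquad u(ib)\ge-1/b .
\]
Then for each $t\in[t_0,b]$ there is a point $\zeta_t$ with $|\zeta_t|=t$, $\Im\zeta_t\ge2t/t_0$ and $u(\zeta_t)\ge-C/t$.
\end{lemma}

\begin{proof}
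For $1\le\tau\le b/t_0$, the function $\tau u(\tau\zeta)$ satisfies the hypotheses with $b/\tau$ in place of $b$. So it suffices to treat $t=t_0$, and we may assume $b>t_0$.

Write $w=-i\zeta=se^{i\alpha}$ with $|\alpha|<\pi/2$, so that $y=s\cos\alpha$. Consider the harmonic function
\[
\Phi=\Re\big(w^{-1}+\tfrac12w^{-10/9}-\tfrac12b^{-1/9}w^{-8/9}\big)
\]
and the open set $U=\{s>t_0,\ \Phi>0\}$. We have $\Phi(ib)\ge1/(2b)$, and $\Phi\le2$ when $s=t_0$. For $|\alpha|\le\pi/2$ we have $\cos\frac{10\alpha}9\le C\cos\alpha-c$ and $\cos\frac{8\alpha}9\ge c$. Therefore, on $\overline U$,
\begin{equation}\label{cone}
\cos\alpha\ge c\big(s^{-1/9}+(s/b)^{1/9}\big).
\end{equation}
This shows that $s\le C_1b$ on $\overline U$ for an absolute $C_1$. It also shows that $y\ge cs^{8/9}\ge2$ there, if $t_0$ is large enough.

By \eqref{cone}, on $\overline U$ we have $s^{-1/4}\le C(\cos\alpha)^{9/4}$ and $(s/b)^{1/4}\le C(\cos\alpha)^{7/4}$. These two inequalities give
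\[
y^{-5/4}+b^{-1/4}y^{-3/4}\le C_2\frac{\cos\alpha}s=C_2\Re w^{-1}.
\]
So the subharmonic function $v=u-C_2\Re w^{-1}$ is nonpositive on $\overline U$.

Let $\gamma\ge0$ be such that $v\le-\gamma$ on $\overline U\cap\{s=t_0\}$. Then $v+\gamma\Phi/2\le0$ on $\partial U$, and hence in $U$. Evaluating at $ib$, we find
\[
-\frac{1+C_2}b\le v(ib)\le-\frac\gamma{4b},
\]
that is, $\gamma\le4(1+C_2)$. Consequently $u\ge v\ge-4(1+C_2)$ at some point of $\overline U\cap\{s=t_0\}$.
\end{proof}

\end{document}
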